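\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theorem style{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\D{\mathcal{D}}
\def\mm{\mathfrak{m}}
\def\a{\alpha}
\def\me{\widetilde{\alpha}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The most singular hypersurfaces of given codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $d\ge4$ and $n\ge128d^3$, a nondegenerate form of degree
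$d$ in $n$ variables has the smallest minimal exponent among all germs of
its codimension. The analogous property of cubic forms was conjectured by
Arnold. For every $n$ and every $\a<n/3$, we also determine the codimension
of the set of germs with minimal exponent at most $\a$ up to a factor $18n$.
In particular, non-rational hypersurface singularities in $n$ variables
occur in codimension $4^{n+O(\log n)}$. The proofs alternate degenerations
to homogeneous forms with reductions of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The singularities that cannot be removed from a family of functions by a
small perturbation become worse as the number of parameters grows. Arnold
proposed to measure this by the singular index, the invariant that governs
the decay of oscillatory integrals. He asked for its largest value
$\beta_l(n)$ in generic $l$-parameter families of functions of $n$
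variables \cite{Ar,AGV}.

We study the complex form of this problem. The singular index of a germ $f$
is then $n/2-\me(f)$, where $\me(f)$ is the minimal exponent. The question
therefore asks for the codimension of the set of germs whose minimal
exponent is at most a given number $\a$. It is also a basic question about
the singularities of birational geometry, since a hypersurface has rational
singularities exactly when its minimal exponent is greater than one
\cite{Sa1}.

Let $(\O,\mm)$ be the local ring of $\A^n$ at the origin. We fix a jet
order $M$ and denote by
$$
Z_\a\subset\O/\mm^{M+1}
$$
the closed set of jets all of whose representatives have minimal exponent
at most $\a$. A germ of multiplicity at least $d\ge2$ has minimal exponent
at most $n/d$. Thus $Z_{n/d}$ contains the linear space $\mm^d/\mm^{M+1}$,
whose codimension is
$$
N_d:=\binom{n+d-1}{n}.
$$
Our first result says that in high dimension there is no cheaper way of
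reaching this exponent.

\begin{thmA}
Let $d\ge4$, $n\ge128d^3$ and $M\ge d$. Then $\mm^d/\mm^{M+1}$ is an
irreducible component of $Z_{n/d}$. Every other component, and every set
$Z_\a$ with $\a<n/d$, has codimension at least
$\big(1+\frac1{64d}\big)N_d$. In particular,
$$
\beta_l(n)=\frac n2-\frac nd
\quad\text{for}\quad
N_d\le l+n+1<\Big(1+\frac1{64d}\Big)N_d .
$$
\end{thmA}

For small $l$ the numbers $\beta_l(n)$ can be read off from the
classification of singularities. On this evidence Arnold conjectured that a
nondegenerate cubic form is the most singular critical point of its
codimension (see \cite[Chapter~6]{AGV}). Theorem~A establishes the same
property for forms of every higher degree, once there are enough variables.

The second result has no assumption on the dimension and covers all
exponents below that of a cubic form.

\begin{thmB}
Let $0<\a<n/3$, let $d=\lceil n/\a\rceil$, and let $M\ge d$. Then
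$$
\frac{N_d}{18n}\le\codim Z_\a\le N_d .
$$
\end{thmB}

This is enough to solve Arnold's problem asymptotically whenever
$n\to\infty$ and $l$ grows faster than every power of $n$
(Corollary~\ref{cor:asymptotic}). Taking $\a=1$, it shows that for
$n\ge4$ the codimension of the non-rational singularities lies between
$\frac1{18n}\binom{2n-1}{n}$ and $\binom{2n-1}{n}$. Taking $\a=k+1$, it
gives the exact exponential growth rate for the failure of $k$-rationality
(Corollary~\ref{cor:rational}).

We expect that $\codim Z_{n/d}=N_d$ for all $n$ and $d$, and we do not
prove this. Outside the range of Theorem~A, and in particular for $d=n$, a
factor linear in $n$ remains between our two bounds.

Several related estimates are known. Varchenko \cite{Va} bounded the
codimension of a $\mu$-constant stratum from below in terms of the spectrum
of the given singularity. Eckl and Pukhlikov \cite{EP} obtained bounds
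quadratic in $n$, in the study of birational rigidity, from the rank of the
quadratic part. Slavov \cite{Sl} estimated the codimension of the
hypersurfaces with a singular locus of large dimension. Exponential lower
bounds, obtained by counting lattice points, appear in the work of Zhuang
\cite{Zh} and Koll\'ar \cite{Ko} for the colength of a single ideal that is
not log canonical. I am not aware of an earlier exponential bound for the
codimension of the non-rational locus.

\medskip

One would like to choose a valuation that accounts for the small exponent
and count the linear conditions it imposes on $f$. The difficulty is that
the valuation moves with $f$. It need not be monomial in any system of
coordinates (Example~\ref{eg:nonlinear}), so the number of its moduli is
hard to compare with the number of conditions.

We avoid valuations and degenerate the whole locus $Z_\a$, one degree at a
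time, to sets of homogeneous forms. If a form of degree $j$ has minimal
exponent smaller than $n/j$, then the projective hypersurface it defines
has an equally bad point. This lowers the dimension by one, at a cost of
only $n-1$ moduli, and the process can be repeated. The resulting recursion
is solved by counting monomials that satisfy a ballot condition, which
gives Theorem~B.

For Theorem~A we compare two consecutive degrees. A component that saves
many conditions in degree $d-1$ contains a nondegenerate form of that
degree in many variables. By the Thom--Sebastiani theorem, the terms of
degree $d$ must then be very singular. The ballot count shows that this
costs more conditions than were saved.

\medskip

Sections~2 to~4 set up the recursion and prove Theorem~B. Section~5 deduces
the statements on generic families. The last two sections contain the proof
of Theorem~A. We work over $\C$, and the codimension of a closed set is the
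least codimension of its irreducible components.

\section{Minimal exponents}

Let $f\in\mm$ be nonzero, and let $b_f(s)$ be its local Bernstein--Sato
polynomial. The \emph{minimal exponent} $\me(f)$ is the negative of the
largest root of $\widetilde b_f(s):=b_f(s)/(s+1)$. It is infinite exactly
when $f\notin\mm^2$. We set $\me(f)=\infty$ if $f$ is a unit, and
$\me(0)=0$. For a polynomial $f$ and a point $p\in\A^n$, we write
$\me_p(f)$ for the minimal exponent of the germ of $f$ at $p$.

The minimal exponent does not change if we multiply by a unit, change
coordinates, or add variables on which $f$ does not depend. We will also
use the following properties.

\begin{thm}[\cite{MP1,Sa2}]\label{thm:known}
\
\begin{enumerate}
\item[(i)] If $T\subset\O$ is a finite dimensional affine subspace and
$\a\ge0$, then $\{f\in T\mid\me(f)\le\a\}$ is Zariski closed.
\item[(ii)] If $f\in\mm^d$ with $d\ge2$, then $\me(f)\le n/d$.
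\item[(iii)] If $g$ and $h$ are forms of degree at least two in disjoint
sets of variables, then $\me(g+h)=\me(g)+\me(h)$.
\end{enumerate}
\end{thm}

Parts (i) and (ii) are contained in \cite[Theorem~E]{MP1}. Part (iii) is a
case of the Thom--Sebastiani theorem of \cite{Sa2}.

The next property of cones is known (see for instance \cite{Pa}). As the
whole induction rests on it, we include a proof.

\begin{prop}\label{prop:cone}
Let $f$ be a nonzero form of degree $j\ge2$ in $n$ variables. If
$\me(f)<n/j$, then $\me_p(f)\le\me(f)$ for some $p\ne0$.
\end{prop}

\begin{proof}
Let $\D$ be the sheaf of differential operators on $\A^n$, let
$J=(f,\partial_1f,\dots,\partial_nf)$, and consider
$$
\mathcal N=\D[s]f^s\big/\D[s]Jf^s .
$$
At a point $p$ with $f(p)=0$, the reduced Bernstein--Sato polynomial is the
minimal polynomial of $s$ on $\mathcal N_p$. Indeed, if
$b(s)f^s=P(s)f^{s+1}$, then $P(-1)$ kills $1$. Hence
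$P(s)=(s+1)P_0(s)+\sum Q_i\partial_i$, and
$$
\frac{b(s)}{s+1}f^s=\Big(P_0(s)f+\sum Q_i\cdot(\partial_if)\Big)f^s.
$$
Conversely, $(s+1)Jf^s\subset\D[s]f^{s+1}$.

Let $\a=\me(f)$, and let $\mathcal N'$ be the direct summand of
$\mathcal N$ on which $s+\a$ is nilpotent. It is nonzero, and is generated
by the image $u$ of $f^s$. Suppose that $\me_p(f)>\a$ for all $p\ne0$. Then
$\mathcal N'$ is supported at the origin, so $u$ is killed by all monomials
of some degree $k$. If $\theta=\sum x_i\partial_i$, the identity
$$
\sum_{|\nu|=k}\frac{k!}{\nu!}\,\partial^\nu x^\nu
=\prod_{i=0}^{k-1}(\theta+n+i)
$$
shows that the right-hand side kills $u$. On the other hand
$\theta u=jsu$, so a power of $\theta+j\a$ also kills $u$. Since $u\ne0$,
we get $j\a=n+i$ for some $i\ge0$. This contradicts $\a<n/j$.
\end{proof}

A form is \emph{nondegenerate} if its only critical point is the origin.
By Proposition~\ref{prop:cone} and Theorem~\ref{thm:known}(ii), a
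nondegenerate form of degree $j\ge2$ in $r$ variables has minimal exponent
$r/j$. In particular, a quadratic form of rank $r$ has minimal exponent
$r/2$.

\section{Degeneration to homogeneous forms}

Let $P(n,M)$ be the space of polynomials of degree at most $M$ in
$x_1,\dots,x_n$. Let $H(n,j)$ be the space of forms of degree $j$, and let
$h(n,j)=\binom{n+j-1}{j}$ be its dimension. For $\a\ge0$ we put
\begin{align*}
X_\a(n,M)&=\{f\in P(n,M)\mid\me(f)\le\a\},\\
B_\a(n,j)&=\{f\in H(n,j)\mid\me(f)\le\a\},
\end{align*}
and we denote by
$$
\varphi_\a(n,j)=\codim\big(B_\a(n,j),H(n,j)\big)
$$
the number of conditions imposed on forms of degree $j$. Both sets are
closed cones by Theorem~\ref{thm:known}(i). Note that $\varphi_\a(n,0)=1$
and $\varphi_\a(n,1)=n$. When $n=0$ we set $\varphi_\a(0,j)=0$ for $j\ge1$.

The set $Z_\a$ is closed as well. Indeed, under the identification
$\O/\mm^{M+1}=P(n,M)$, it is the intersection over all $u\in\mm^{M+1}$ of
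the closed sets $\{f\mid\me(f+u)\le\a\}$. Taking $u=0$ we see that
\begin{equation}\label{eq:ZX}
Z_\a\subset X_\a(n,M).
\end{equation}

\begin{rmk}\label{rmk:initial}
Give the variables positive integer weights $w_i$, and let $\lambda$ be the
least weight of a monomial of $f\in X_\a(n,M)$. The polynomials
$t^{-\lambda}f(t^{w_1}x_1,\dots,t^{w_n}x_n)$ lie in $X_\a(n,M)$ for
$t\ne0$. Hence so does their limit at $t=0$, which is the part of $f$ of
weight $\lambda$.
\end{rmk}

\begin{prop}\label{prop:layers}
We have
$$
\codim\big(X_\a(n,M),P(n,M)\big)\ge\sum_{j=0}^M\varphi_\a(n,j).
$$
\end{prop}

\begin{proof}
Let $X^j=X_\a(n,M)\cap\mm^j$. By Remark~\ref{rmk:initial}, taking the term
of degree $j$ defines a morphism $X^j\to B_\a(n,j)$. Its fiber over $0$ is
$X^{j+1}$. Every irreducible component of $X^j$ is a cone, and therefore
meets this fiber. The theorem on the dimension of fibers gives
$$
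\dim X^{j+1}\ge\dim X^j-\dim B_\a(n,j).
$$
Since $X^{M+1}=\{0\}$, it suffices to sum these inequalities.
\end{proof}

\begin{prop}\label{prop:recursion}
If $j\ge2$ and $n>j\a$, then
$$
\varphi_\a(n,j)\ge1+\sum_{i=2}^j\varphi_\a(n-1,i).
$$
\end{prop}

\begin{proof}
If $n=1$, then $\me(x^j)=1/j>\a$, and both sides equal $1$. Let $n\ge2$,
and consider
$$
I=\{([p],f)\in\P^{n-1}\times H(n,j)\mid\me_p(f)\le\a\}.
$$
Near $p=(0,\dots,0,1)$ we have $f=x_n^jf(x_1/x_n,\dots,x_{n-1}/x_n,1)$.
Thus dehomogenization identifies the fiber of $I$ over $[p]$ with
$X_\a(n-1,j)$. The set $I$ is $\GL_n$-invariant, so
$\dim I=n-1+\dim X_\a(n-1,j)$.

By Proposition~\ref{prop:cone}, the image of $I$ in $H(n,j)$ contains
$B_\a(n,j)$. Using Proposition~\ref{prop:layers}, we obtain
$$
\varphi_\a(n,j)\ge\sum_{i=0}^j\varphi_\a(n-1,i)-(n-1).
$$
The terms with $i=0$ and $i=1$ add up to $n$.
\end{proof}

The recursion accounts for singularities that no choice of coordinates and
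weights can detect, such as the following.

\begin{eg}\label{eg:nonlinear}
Let $Q$ be a nondegenerate quadratic form in $n\ge3$ variables, let
$2e\ge n$, and let $f\in Q^e+\mm^{2e+1}$. The form $Q^e$ is semistable. So
in any coordinates, a monomial valuation $v$ with weights $w_i$ satisfies
$\sum w_i/v(f)\ge n/2e$.

Now blow up the origin. Take the valuation with weight $1$ on the
exceptional divisor and weight $1/e$ on the proper transform of $\{Q=0\}$.
It has log discrepancy $n+1/e$, and its value on $f$ is at least $2e+1$.
Since $\min\{\me(f),1\}$ is the log canonical threshold of $f$, we get
$$
\me(f)\le\frac{n+1/e}{2e+1}<\frac n{2e}.
$$
\end{eg}

\section{Counting monomials}

We solve the recursion by comparing it with a count of monomials.

\begin{defi}
Fix $\a\ge0$. A monomial $x_{i_1}\cdots x_{i_j}$ with $j\ge2$ and
$i_1\le\dots\le i_j$ is \emph{admissible} if
$$
i_1>2\a\quad\text{and}\quad i_k>k\a\ \text{ for every $k$.}
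$$
It is \emph{exceptional} if $j\ge3$ and $i_1<i_2=i_3$.
\end{defi}

Let $\sigma(n,j)$ be the number of admissible monomials of degree $j$ in
$x_1,\dots,x_n$, and let $\sigma'(n,j)$ be the number of those that are not
exceptional. Throughout this section we write
$$
a=\lfloor2\a\rfloor,\qquad m=n-a.
$$

\begin{lem}\label{lem:admissible}
For $j\ge2$ we have $\varphi_\a(n,j)\ge\sigma'(n,j)\ge\frac12\sigma(n,j)$.
\end{lem}

\begin{proof}
If $n\le j\a$, there are no admissible monomials and nothing to prove.
Assume that $n>j\a$. The set $B_\a(n,2)$ consists of the quadratic forms of
rank at most $a$, so
$$
\varphi_\a(n,2)=\binom{m+1}{2}=\sigma'(n,2).
$$

Let $j\ge3$. Write a monomial counted by $\sigma'(n,j)$ as $u\,x_n^{j-i}$,
where $u$ has degree $i$ in $x_1,\dots,x_{n-1}$. We cannot have $i=1$,
because the monomial would be exceptional. If $i\ge2$, then $u$ is
admissible and not exceptional. Hence
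$$
\sigma'(n,j)\le1+\sum_{i=2}^j\sigma'(n-1,i).
$$
The first inequality follows from Proposition~\ref{prop:recursion} by
induction on $n$.

For the second, replace $i_2$ by $i_1$ in an exceptional admissible
monomial. The result is not exceptional, and it is admissible because
$i_1>2\a$. It determines the original monomial, since $i_2=i_3$.
\end{proof}

The admissible monomials are counted with the cycle lemma of Dvoretzky and
Motzkin \cite{DM}, which we need for real numbers.

\begin{lem}\label{lem:cycle}
Let $c_1,\dots,c_m$ be real numbers, each at most $1$, with sum $s>0$. Then
at least $\lceil s\rceil$ of the $m$ cyclic shifts of this sequence have
all their partial sums positive.
\end{lem}

\begin{proof}
Extend the sequence periodically, and let $S_t=c_1+\dots+c_t$ and
$L_t=\min_{u\ge t}S_u$. The sequence $L_t$ is nondecreasing, and
$L_m=L_0+s$. If $L_{t+1}>L_t$, then $S_u>S_t$ for all $u>t$, so the shift
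starting at $c_{t+1}$ has positive partial sums. In this case
$L_{t+1}-L_t\le S_{t+1}-S_t\le1$. This must therefore happen for at least
$s$ values of $t$ in $\{0,\dots,m-1\}$.
\end{proof}

\begin{prop}\label{prop:forms}
Let $j\ge2$, and assume that $s:=n-j\a$ is positive. Then
$$
\varphi_\a(n,j)\ge\frac{\lceil s\rceil}{2m}\,h(m,j)
=\frac{\lceil s\rceil}{2j}\binom{m+j-1}{j-1}.
$$
\end{prop}

\begin{proof}
Note that $m\ge1$ and that $\gamma:=\a-a/j$ is nonnegative. To a monomial
$x_{a+1}^{\nu_1}\cdots x_n^{\nu_m}$ of degree $j$ we attach the sequence
$c_t=1-\gamma\nu_t$. Its terms are at most $1$, and their sum is
$m-\gamma j=s$.

If all partial sums are positive, then the monomial is admissible. Indeed
$i_1\ge a+1>2\a$. Moreover, if $i_k=a+t$, then $\nu_1+\dots+\nu_t\ge k$, so
that
$$
i_k=a+t>a+\gamma k\ge k\a.
$$
We count the pairs consisting of a monomial and a cyclic shift of its
exponents with positive partial sums. Lemma~\ref{lem:cycle} gives
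$m\,\sigma(n,j)\ge\lceil s\rceil h(m,j)$, and we conclude by
Lemma~\ref{lem:admissible}.
\end{proof}

We will use two elementary facts. First, for $1\le m\le n$,
\begin{equation}\label{eq:ratio}
\binom{m+d-1}{d-1}=N_d\prod_{i=1}^{d-1}\frac{m+i}{n+i}
\ge\Big(\frac mn\Big)^{d-1}N_d .
\end{equation}
Second, the function $e\mapsto(1-2/e)^{e-1}$ is increasing for $e\ge3$. It
takes the value $1/9$ at $e=3$ and $1/8$ at $e=4$.

The next statement contains Theorem~B.

\begin{thm}\label{thm:general}
Let $0<\a<n/3$, $d=\lceil n/\a\rceil$ and $M\ge d$. Then
$$
\frac{N_d}{18n}\le\codim X_\a(n,M)\le\codim Z_\a\le N_d .
$$
\end{thm}

\begin{proof}
Since $n/d\le\a$, the last two inequalities follow from \eqref{eq:ZX} and
Theorem~\ref{thm:known}(ii). Every $j\le d-1$ satisfies $j\a<n$. By
Propositions~\ref{prop:layers} and~\ref{prop:forms} and by
\eqref{eq:ratio},
$$
\codim X_\a(n,M)\ge1+n+\sum_{j=2}^{d-1}\frac{h(m,j)}{2m}
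\ge\frac1{2m}\binom{m+d-1}{d-1}
\ge\frac{N_d}{2n}\Big(\frac mn\Big)^{d-2}.
$$
Finally, $m/n\ge1-2\a/n>1-2/(d-1)$ and $d-1\ge3$. Hence
$(m/n)^{d-2}\ge1/9$.
\end{proof}

\section{Generic families}

Consider a generic family of functions of $n$ variables depending on $l$
parameters. The singular point and the critical value are free to move. By
transversality, the family therefore avoids every invariant set of jets of
codimension greater than $l+n+1$. Accordingly, we take the following as the
definition of the complex version of Arnold's numbers.

\begin{defi}
The number $\beta_l(n)$ is the supremum of $n/2-\a$ over all $\a$ such that
$\codim Z_\a\le l+n+1$ for some jet order $M$.
\end{defi}

The codimension of $Z_\a$ does not increase with $M$, so $M$ can be taken as
large as we wish. For example, $N_3=10$ when $n=3$. This corresponds to
$l=6$, the first number of parameters for which singularities that are not
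simple appear.

Theorem~A is a consequence of the following result.

\begin{thm}\label{thm:components}
Let $d\ge4$, $n\ge128d^3$ and $M\ge d$. If $Z$ is an irreducible component
of $Z_{n/d}$ that is not contained in $\mm^d/\mm^{M+1}$, then
$$
\codim Z\ge\Big(1+\frac1{64d}\Big)N_d .
$$
\end{thm}

We postpone the proof to the last two sections, and first draw the
conclusions.

\begin{proof}[Proof of Theorem~A]
The linear space $\mm^d/\mm^{M+1}$ lies in $Z_{n/d}$ and has codimension
$N_d$. By Theorem~\ref{thm:components} it is a component, and the other
components satisfy the stated bound.

Let $\a<n/d$, and let $Z'$ be a component of $Z_\a$. If $Z'$ is not
contained in $\mm^d/\mm^{M+1}$, then it lies in one of the other components
of $Z_{n/d}$, and we are done. Otherwise the terms of degree $d$ of its
elements lie in $B_\a(n,d)$, by Remark~\ref{rmk:initial}. Thus
$\codim Z'\ge N_d+\varphi_\a(n,d)$. Here $n-\lfloor2\a\rfloor\ge n(1-2/d)$,
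so Proposition~\ref{prop:forms} and \eqref{eq:ratio} give
$\varphi_\a(n,d)\ge N_d/16d$. The formula for $\beta_l(n)$ now follows from
the definition.
\end{proof}

When $N_d$ is much larger than $n$, the factor lost in Theorem~B has little
effect on $d$.

\begin{cor}\label{cor:asymptotic}
Let $d=d(n,l)$ be the largest integer such that $N_d\le l$. If $n\to\infty$
and $\log l/\log n\to\infty$, then
$$
\frac n2-\beta_l(n)=\big(1+o(1)\big)\frac nd .
$$
\end{cor}

\begin{proof}
We have $l<N_{d+1}\le(n+1)^d$, so $d\to\infty$. Clearly
$n/2-\beta_l(n)\le n/d$. Fix $0<\epsilon<1$, and let
$e=d+1+\lceil\epsilon d\rceil\le3d$. Since $N_{j+1}/N_j=1+n/j$, we have
$$
N_e\ge R^\epsilon\,l,\quad\text{where}\quad R=\Big(1+\frac n{3d}\Big)^d .
$$
If $d\ge n$, then $R\ge(4/3)^n$. If $d\le n$, then
$l<N_{d+1}\le\big(3(1+n/d)\big)^d\le R^9$. In both cases $R^\epsilon>36n$
eventually, and hence $N_e>18n(l+n+1)$. By Theorem~B we get
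$n/2-\beta_l(n)\ge n/e$.
\end{proof}

A hypersurface has $k$-rational singularities if and only if its minimal
exponent is greater than $k+1$ at every point \cite{FL,MP2}. For $k=0$ these
are the rational singularities.

\begin{cor}\label{cor:rational}
Let $k\ge0$, $n>3(k+1)$, $d=\lceil n/(k+1)\rceil$ and $M\ge d$. In the space
of hypersurfaces of degree $M$ in $\P^n$, those whose singularities are not
$k$-rational form a closed set of codimension $c$ with
$$
\frac{N_d}{18n}-n\le c\le N_d .
$$
For fixed $k$ and $n\to\infty$, uniformly in $M$,
$$
c^{1/n}\longrightarrow
\bigg(\frac{(k+2)^{k+2}}{(k+1)^{k+1}}\bigg)^{1/(k+1)} .
$$
For $k=0$ the limit is $4$.
\end{cor}

\begin{proof}
The equations that fail to be $k$-rational at a given point of $\P^n$ form
a copy of $X_{k+1}(n,M)$. As the point moves, these sets form a closed
subbundle over $\P^n$ of the trivial family of all equations. The bounds
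follow from Theorem~\ref{thm:general}, and the limit from Stirling's
formula.
\end{proof}

\section{Invariant families of forms and jets}

This section contains two lemmas needed for Theorem~\ref{thm:components}.
The first extracts a nondegenerate form from a large family of forms.

\begin{lem}\label{lem:rank}
Let $j\ge2$, and let $Y\subset H(n,j)$ be a nonzero irreducible closed
$\GL_n$-invariant set. Let $\rho\ge1$ be the codimension in $\A^n$ of the
critical locus of a general member of $Y$.
\begin{enumerate}
\item[(i)] We have $\dim Y\le\rho\,h(n,j-1)$.
\item[(ii)] For $1\le r\le\rho$, the set $Y$ contains a nondegenerate form
in the variables $x_1,\dots,x_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the set of pairs $(g,p)\in Y\times\A^n$ with $dg(p)=0$. Let
$\Sigma$ be an irreducible component of it that dominates $Y$ with general
fiber of dimension $n-\rho$. Take a general $g\in Y$ and an irreducible
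component $S$ of the fiber of $\Sigma$ over $g$. Then $S$ is a cone of
dimension $n-\rho$.

By generic smoothness, at a general $p\in S$ every $\dot g\in T_gY$ lifts
to a tangent vector $(\dot g,\dot p)$ of $\Sigma$. The function
$(g,p)\mapsto g(p)$ vanishes on $\Sigma$ by Euler's formula.
Differentiating it, we find
$$
0=\dot g(p)+dg(p)(\dot p)=\dot g(p).
$$
Thus all forms in $T_gY$ vanish on $S$. By Noether normalization, $S$
imposes at least $h(n-\rho,j)$ conditions on forms of degree $j$. Since
$h(i,j)-h(i-1,j)=h(i,j-1)$, we obtain
$$
\dim Y\le h(n,j)-h(n-\rho,j)\le\rho\,h(n,j-1).
$$

For (ii), a general linear subspace of dimension $r\le\rho$ meets the
critical locus of $g$ only at the origin. By Bertini's theorem, the
restriction of $g$ to it is nondegenerate. After a linear change of
coordinates the subspace is $\{x_{r+1}=\dots=x_n=0\}$. The restriction is
then the limit at $t=0$ of the forms
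$g(x_1,\dots,x_r,tx_{r+1},\dots,tx_n)$, which belong to $Y$.
\end{proof}

Let $G$ be the connected group acting on $\O/\mm^{M+1}$ that is generated
by linear changes of coordinates and by multiplication by units. It
preserves $Z_\a$, and hence each of its irreducible components. The second
lemma removes the terms of degree less than $d-1$ from such a component,
while keeping some terms of degree $d-1$.

\begin{lem}\label{lem:sweep}
Let $M\ge d\ge2$, and let $Z\subset\mm/\mm^{M+1}$ be an irreducible closed
$G$-invariant set not contained in $\mm^d/\mm^{M+1}$. Then there is an
irreducible closed $G$-invariant set $W\subset Z\cap(\mm^{d-1}/\mm^{M+1})$
such that
\begin{enumerate}
\item[(i)] $\dim W\ge\dim Z-N_{d-1}$, and
\item[(ii)] the image $Y$ of $W$ in $H(n,d-1)$ is closed and nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_j\subset\mm^j/\mm^{M+1}$ be any irreducible closed $G$-invariant
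set, with $j\le d-1$. If $f\in W_j$, then its term of degree $j$ is the
limit of $t^{-j}f(tx)$, and so lies in $W_j$. The image $Y_j$ of $W_j$ in
$H(n,j)$ is therefore the closed set $W_j\cap H(n,j)$.

Suppose that $Y_j\ne\{0\}$. Choose coordinates in which some member of
$Y_j$ involves $x_1^j$, and scale the other variables to zero. This shows
that $x_1^j\in W_j$. Then $(t+x_1)x_1^j\in W_j$ for $t\ne0$, and hence
$x_1^{j+1}\in W_j$.

Let $W_{j+1}$ be an irreducible component containing $x_1^{j+1}$ of the
fiber of $W_j\to Y_j$ over $0$. It is $G$-invariant because $G$ is
connected, and its image in $H(n,j+1)$ is nonzero. Moreover,
$$
\dim W_{j+1}\ge\dim W_j-h(n,j).
$$

We start with $W_j=Z$, where $j\le d-1$ is the largest integer such that
$Z\subset\mm^j/\mm^{M+1}$. We repeat the construction until we reach
$W=W_{d-1}$. Property (i) holds because $\sum_{j\le d-2}h(n,j)=N_{d-1}$.
\end{proof}

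\section{Proof of Theorem~\ref{thm:components}}

Let $d\ge4$ and $n\ge128d^3$, and let $Z$ be a component of $Z_{n/d}$ not
contained in $\mm^d/\mm^{M+1}$. We write $N=N_d$, and note that
\begin{equation}\label{eq:N}
N_{d-1}=\frac{d-1}{n+d-1}\,N\le\frac{N}{128d^2}.
\end{equation}
The proof consists of three steps.

\begin{step}
We first bound the number of conditions that $Z$ saves in degrees less than
$d$. Let $W$ and $Y\subset H(n,d-1)$ be given by Lemma~\ref{lem:sweep}, and
set
$$
y=N_{d-1}+\dim Y .
$$
Then $y\le N_{d-1}+h(n,d-1)=N$. Let $\rho\ge1$ be the integer attached to
$Y$ in Lemma~\ref{lem:rank}. Since $h(n,d-2)\le N_{d-1}$, part (i) of that
lemma and \eqref{eq:N} give
\begin{equation}\label{eq:y}
y\le(\rho+1)N_{d-1}\le\frac{\rho}{64d^2}\,N .
\end{equation}

Let $r=\min\{\rho,64d^2\}$, so that $r\le n/2d$. By
Lemma~\ref{lem:rank}(ii), the set $Y$ contains a nondegenerate form
$g(x_1,\dots,x_r)$ of degree $d-1$. The fiber of $W\to Y$ over $g$ is
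nonempty. We write it as $g+F$, where $F\subset\mm^d/\mm^{M+1}$ is closed.
We have
$$
\dim F\ge\dim W-\dim Y\ge\dim Z-y .
$$
If $\kappa$ is the codimension of $F$ in $\mm^d/\mm^{M+1}$, this reads
\begin{equation}\label{eq:kappa}
\codim Z\ge N+\kappa-y .
\end{equation}
\end{step}

\begin{step}
Next we show that the presence of $g$ forces the elements of $F$ to be very
singular. For $f\in F$, regarded as a polynomial of degree at most $M$, let
$\bar f\in H(n-r,d)$ be the restriction of its term of degree $d$ to
$\{x_1=\dots=x_r=0\}$.

Give weight $d$ to $x_1,\dots,x_r$ and weight $d-1$ to the other variables.
Then $g$ is homogeneous of weight $d(d-1)$. Every monomial of degree at
least $d$ has weight at least $d(d-1)$. Equality holds only for the
monomials of degree $d$ in $x_{r+1},\dots,x_n$. The part of least weight of
$g+f$ is therefore $g+\bar f$. By \eqref{eq:ZX}, Remark~\ref{rmk:initial}
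and Theorem~\ref{thm:known}(iii),
$$
\frac r{d-1}+\me(\bar f)=\me(g+\bar f)\le\frac nd .
$$
In other words,
$$
\bar f\in B_{\a'}(n-r,d)
\quad\text{for}\quad\a'=\frac nd-\frac r{d-1}>0 .
$$
The map $f\mapsto\bar f$ is a linear surjection from $\mm^d/\mm^{M+1}$ onto
$H(n-r,d)$. We conclude that
$$
\kappa\ge\varphi_{\a'}(n-r,d).
$$
\end{step}

\begin{step}
It remains to compare $\kappa$ with $y$. The number
$$
s=(n-r)-d\a'=\frac r{d-1}
$$
is positive, so Proposition~\ref{prop:forms} applies to
$\varphi_{\a'}(n-r,d)$. The integer $m=n-r-\lfloor2\a'\rfloor$ satisfies
$m\ge(n-r)(1-2/d)$. As $r\le n/2d$ and $d\ge4$, we have
$$
\Big(\frac mn\Big)^{d-1}
\ge\Big(1-\frac rn\Big)^{d-1}\Big(1-\frac2d\Big)^{d-1}
\ge\frac12\cdot\frac18 .
$$
Together with \eqref{eq:ratio}, this yields
$$
\kappa\ge\frac{\lceil s\rceil}{32d}\,N .
$$

If $\rho\ge64d^2$, then $s\ge64d$, so $\kappa\ge2N$ and $\kappa-y\ge N$.
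Otherwise $r=\rho$ and $\rho/d\le\lceil s\rceil$. In this case \eqref{eq:y}
gives $y\le\lceil s\rceil N/64d$, and hence
$$
\kappa-y\ge\frac{\lceil s\rceil}{64d}\,N\ge\frac N{64d}.
$$
In both cases \eqref{eq:kappa} shows that
$\codim Z\ge\big(1+\frac1{64d}\big)N$. The proof of
Theorem~\ref{thm:components}, and with it that of Theorem~A, is complete.
\qed
\end{step}

\begin{thebibliography}{AGV}

\bibitem[Ar]{Ar}
V.~I.~Arnold, \emph{Remarks on the stationary phase method and Coxeter
numbers}, Russian Math. Surveys \textbf{28} (1973), no.~5, 19--48.

\bibitem[AGV]{AGV}
V.~I.~Arnold, S.~M.~Gusein-Zade and A.~N.~Varchenko, \emph{Singularities of
differentiable maps, Vol.~II}, Birkh\"auser, Boston, 1988.

\bibitem[DM]{DM}
A.~Dvoretzky and Th.~Motzkin, \emph{A problem of arrangements}, Duke Math.
J. \textbf{14} (1947), 305--313.

\bibitem[EP]{EP}
Th.~Eckl and A.~Pukhlikov, \emph{On the locus of nonrigid hypersurfaces},
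in: Automorphisms in birational and affine geometry, Springer, 2014.

\bibitem[FL]{FL}
R.~Friedman and R.~Laza, \emph{Higher Du Bois and higher rational
singularities}, with an appendix by M.~Saito, Duke Math. J. \textbf{173}
(2024).

\bibitem[Ko]{Ko}
J.~Koll\'ar, \emph{The rigidity theorem of
Fano--Segre--Iskovskikh--Manin--Pukhlikov--Corti--Cheltsov--de
Fernex--Ein--Musta\c{t}\u{a}--Zhuang}, in: Birational geometry of
hypersurfaces, Springer, 2019.

\bibitem[MP1]{MP1}
M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals for $\mathbb
Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma
\textbf{8} (2020), e19.

\bibitem[MP2]{MP2}
M.~Musta\c{t}\u{a} and M.~Popa, \emph{On $k$-rational and $k$-Du Bois local
complete intersections}, Algebr. Geom. \textbf{12} (2025).

\bibitem[Pa]{Pa}
S.~G.~Park, \emph{The GIT stability and Hodge structures of hypersurfaces
via minimal exponent}, preprint, 2025.

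\bibitem[Sa1]{Sa1}
M.~Saito, \emph{On $b$-function, spectrum and rational singularity}, Math.
Ann. \textbf{295} (1993), 51--74.

\bibitem[Sa2]{Sa2}
M.~Saito, \emph{On microlocal $b$-function}, Bull. Soc. Math. France
\textbf{122} (1994), 163--184.

\bibitem[Sl]{Sl}
K.~Slavov, \emph{The moduli space of hypersurfaces whose singular locus has
high dimension}, Math. Z. \textbf{279} (2015), 139--162.

\bibitem[Va]{Va}
A.~N.~Varchenko, \emph{A lower bound for the codimension of the stratum
$\mu=\mathrm{const}$ in terms of the mixed Hodge structure}, Moscow Univ.
Math. Bull. \textbf{37} (1982), no.~6.

\bibitem[Zh]{Zh}
Z.~Zhuang, \emph{Birational superrigidity and K-stability of Fano complete
intersections of index~1}, Duke Math. J. \textbf{169} (2020), 2205--2229.

\end{thebibliography}

\end{document}
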